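\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\db}{\bar\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Homotopy types of symplectic manifolds]{On the homotopy type of closed symplectic manifolds below the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

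Since Thurston's example \cite{Th}, much of what we know about the homotopy types of closed symplectic manifolds has come from comparing them with K\"ahler manifolds. A closed K\"ahler manifold has
\begin{enumerate}
\item even Betti numbers in odd degrees;
\item the Hard Lefschetz property;
\item a formal minimal model, and hence trivial Massey products.
\end{enumerate}
Each of these can fail for a closed symplectic manifold $(M^{2n},\omega)$. What obviously survives is the condition $[\omega]^n\ne0$. Ib\'a\~nez, Rudyak, Tralle and Ugarte \cite[Theorem 3.1]{IRTU} tabulated the combinations of (1)--(3) known to occur for symplectically aspherical and for simply-connected manifolds. Behind their tables lies a more general problem.

\medskip\noindent
{\bf Question:} Which restrictions, apart from $[\omega]^n\neq0$, does a symplectic form impose on the homotopy type of a closed manifold?
\medskip

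We prove that below the middle dimension there are none. Call a map \emph{$n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. Our main result is the following (Theorem \ref{main}).

\medskip\noindent
\emph{Let $n\ge2$, let $X$ be a connected CW-complex with finite $n$-skeleton, and let $a\in H^2(X;\Q)$ and $z\in H_{2n}(X;\Q)$ satisfy $\langle a^n,z\rangle>0$. Then there are a closed symplectic manifold $(M^{2n},\omega)$ and an $n$-connected map $f\colon M\to X$ such that $[\omega]=f^*a$ and $f_*[M]$ is a positive multiple of $z$.}
\medskip

The inequality is necessary, and the connectivity is optimal for every $n$. There is no assumption on $\pi_1(X)$ and no tangential assumption. The theorem does not control the $n$-th Betti number of $M$, so it does not decide whether a given manifold is symplectic.

Two earlier results are closest. Gompf \cite{G1} realized every finitely presented group as the fundamental group of a closed symplectic manifold. Fine and Panov \cite{FP} showed that every closed oriented manifold of even dimension receives a map of positive degree from a symplectic one; their theorem prescribes neither the symplectic class nor the homotopy groups.

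We give three applications. First, every simply-connected cohomologically symplectic Poincar\'e duality algebra is the cohomology of a closed symplectic manifold, up to extra classes in the middle degree (Corollary \ref{algebra}). Second, recall that $(M,\omega)$ is \emph{symplectically aspherical} if $\omega$ vanishes on $\pi_2(M)$. The problem of describing the fundamental groups of such manifolds is posed in \cite{IKRT,KRT}. Corollary \ref{groups} solves it in every dimension $2n\ge4$: they are the finitely presented groups $G$ with a class $a\in H^2(G;\Q)$ such that $a^n\ne0$.

Third, for every line of both tables of \cite{IRTU} we determine exactly the dimensions in which it occurs (Theorem \ref{tables}). Many examples have been found since the tables appeared. See \cite{N,Bo} for formal aspherical manifolds without the Hard Lefschetz property, and \cite{C,CFM} for non-formal manifolds with it. The survey \cite{BFM} fills in the first table with ``non-simply-connected'' in place of ``symplectically aspherical''. As far as we know, a symplectically aspherical Hard Lefschetz manifold with a non-trivial Massey product was still missing.

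The proof starts from the $h$-principle of Eliashberg and Murphy \cite{EM}. It produces symplectic manifolds of very general topology, but with an overtwisted concave boundary, which cannot be filled. We give two ways of passing from these to closed manifolds. In Section 3 we find Donaldson divisors which miss a concave boundary and still satisfy the Lefschetz hyperplane theorem. In Section 4 we find an overtwisted manifold which becomes fillable in a branched double cover. In Section 5 the second device realizes the class $z$, and the first one performs surgery below the middle dimension.

\section{Preliminaries and notation}

Homology and cohomology have rational coefficients unless we indicate otherwise. Manifolds may be disconnected, and contact structures are cooriented. Symplectic vector bundles are regarded as complex ones.

Let $E$ be a complex vector bundle over a finite complex $T$. An \emph{$E$-manifold over $T$} is a compact manifold $Q$ with a map $g\colon Q\to T$ and a stable real isomorphism $TQ\cong g^*E$. In particular, $Q$ is oriented.

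\begin{recollection}\label{rec}
(i) By the Pontryagin--Thom construction and Serre's finiteness theorem, the fundamental class identifies the bordism groups of closed $E$-manifolds, tensored with $\Q$, with $H_*(T)$.

(ii) Let $j\ge1$. A $(j-1)$-connected map from a finite complex to a finite connected complex becomes $j$-connected after attaching finitely many $j$-cells to the source. If a $j$-cell mapping to $T$ is attached to the boundary of an $E$-manifold of dimension $>2j$, then it can be thickened to a handle over which the $E$-structure extends. See \cite[\S1]{W}.
\end{recollection}

\begin{lemma}\label{destab}
Let $C^{2n}$, $n\ge2$, be a connected $E$-manifold. Let $J$ be a complex structure on $TC|_{\partial C}$ for which the stable isomorphism with $g^*E$ is complex linear. After connected sums with copies of $S^1\times S^{2n-1}$ or $S^2\times S^{2n-2}$, mapped to a point, both $J$ and this complex stable isomorphism extend over $C$.
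\end{lemma}

\begin{proof}
Since $U/U(n)$ is $2n$-connected, $g^*E$ is stably isomorphic, rel $\partial C$, to a complex bundle $E'$ of rank $n$ extending $(TC|_{\partial C},J)$. The real bundles $TC$ and $E'$ are stably isomorphic rel $\partial C$, so they differ by a multiple of $TS^{2n}$ on the top cell. Thus their relative Euler numbers differ by an even integer, and the bundles are isomorphic rel $\partial C$ if this integer is zero. The two connected sums change the Euler number of $TC$ by $-2$ and $+2$, and do not change that of $E'$.
\end{proof}

The first part of the next theorem is proved in \cite{BEM}, and the second is \cite[Theorem 1.1]{EM}.

\begin{theorem}\label{flex}
{\rm(i)} Every almost contact structure on a closed manifold of dimension $\ge3$ is homotopic to an overtwisted contact structure.

{\rm(ii)} Let $C^{2n}$, $n\ge2$, be a connected cobordism between non-empty contact manifolds $\partial_-C$ and $\partial_+C$, with an almost complex structure compatible with the contact structures at the ends. Suppose that a component of $\partial_-C$ is overtwisted and, if $n=2$, that a component of $\partial_+C$ is overtwisted too. Then $C$ is a Liouville cobordism between these contact manifolds, in the given homotopy class of almost complex structures rel $\partial C$.\qed
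\end{theorem}

A \emph{cap} is a compact symplectic manifold $(W,\omega)$ with non-empty boundary, together with a primitive $\lambda$ of $\omega$ near $\partial W$ whose Liouville field points inwards. It has a relative class $[\omega,\lambda]\in H^2(W,\partial W;\R)$. A \emph{prequantization} of the cap is a Hermitian line bundle $\mathcal L$, trivialized near $\partial W$, whose relative Chern class is $[\omega,\lambda]$. Such a bundle has a unitary connection with curvature $-2\pi i\omega$ which equals $d-2\pi i\lambda$ near $\partial W$.

A Liouville cobordism or Liouville domain with positive end $\partial W$ can be glued to $W$, after scaling it down and inserting a piece of the symplectization. The class of the result is the extension of $[\omega,\lambda]$ by zero.

Now consider a symplectic manifold, possibly non-compact, with a compatible almost complex structure $J$ and a Hermitian line bundle $\mathcal L$ of curvature $-2\pi i\omega$. Derivatives of sections of $\mathcal L^k$ are measured in the metric $g_k=k\omega(\cdot,J\cdot)$. A sequence of sections $\sigma=\sigma_k$ is \emph{asymptotically holomorphic with constant $A$} if
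\[
|\sigma|,\ |\nabla\sigma|,\ |\nabla^2\sigma|\le A,\qquad |\db\sigma|,\ |\nabla\db\sigma|\le Ak^{-1/2}.
\]
We need Mohsen's relative version \cite[\S1]{Mo} of Donaldson's theorem \cite{D}.

\begin{theorem}\label{mohsen}
Let $Q$ be a compact submanifold, let $\sigma$ be asymptotically holomorphic, and let $\eps>0$. There are $\eta>0$ and a sequence $\sigma'$, with $\sigma'-\sigma$ asymptotically holomorphic with constant $\eps$, such that the following holds for large $k$. At each point of $Q$, either $|\sigma'|\ge\eta$, or $|\ell\circ\nabla\sigma'|_{TQ}|\ge\eta$ for every real linear functional $\ell$ of norm one on the fibre.\qed
\end{theorem}

If $H\subset TQ$ has real codimension at most one, we may choose $\ell$ to vanish on the image of $H^\perp$. Hence
\begin{equation}\label{eq:tr}
\max\bigl(|\sigma'|,\ |\nabla\sigma'|_H|\bigr)\ge\eta\quad\text{on }Q.
\end{equation}

Finally, we use a theorem of Miller \cite{Mi} and a special case of a theorem of Fern\'andez and Mu\~noz \cite[Theorem 3.1]{FM}.

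\begin{theorem}\label{formal}
{\rm(i)} Closed simply-connected manifolds of dimension $\le6$ are formal.

{\rm(ii)} A closed connected oriented $2n$-manifold is formal if all generators of degree $\le n-1$ of its minimal model are closed.\qed
\end{theorem}

\section{Donaldson divisors in symplectic caps}

Let $(Y,\alpha)$ be a closed contact manifold with Reeb field $R$, and put $\xi=\ker\alpha$. We call a function $\phi\colon Y\to\C$ \emph{admissible} if there is a $d\alpha$-compatible complex structure on $\xi$ such that, at every zero of $\phi$, we have $d\phi(R)=0$ and $d\phi|_\xi$ is non-zero and complex linear. The constant $1$ is admissible.

\begin{theorem}\label{divisor}
Let $(W^{2m},\omega,\lambda)$, $m\ge2$, be a cap with a prequantization $\mathcal L$, and let $\phi$ be admissible on $(\partial W,\lambda|_{\partial W})$. For all large $k$ there is a section $s$ of $\mathcal L^k$ with the following properties.
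\begin{enumerate}
\item[(i)] Near $\partial W$, the section $s$ is $\phi$ times a positive function.
\item[(ii)] It is transverse to zero, $D=s^{-1}(0)$ is symplectic, and $\nabla s$ preserves orientation on the symplectic normal bundle of $D$.
\item[(iii)] If $\phi=1$, then $D$ is closed and $D\to W$ is $(m-1)$-connected.
\end{enumerate}
\end{theorem}

We add to a Donaldson section a second section which dominates it near the boundary. Dominating sections are used in a similar way by Auroux, Gayet and Mohsen \cite{AGM}; see also \cite{Gi}. Transversality along contact hyperplanes goes back to \cite{IMP}, and divisors which meet a contact boundary are studied in \cite{P}.

\begin{proof}
Write a collar of $Y=\partial W$ as $[1,1+4\delta]\times Y$, with $\lambda=r\alpha$ and $\nabla=d-2\pi i\lambda$. Put $c=1+2\delta$ and $\Gamma=\phi^{-1}(0)$, and extend $\phi$ independently of $r$. Near $\Gamma$ we have the subbundle $\xi'=\xi\cap\ker d\phi$, and $T\Gamma=\xi'\oplus\R R$. Choose a compatible $J$ which, on the collar, is the given structure on $\xi$ and sends $r\partial_r$ to $R$. Then $dr+i\lambda$ has type $(1,0)$. Moreover, $\db\phi$ vanishes where $\phi$ does. Since $\phi$ vanishes transversally, $|\db\phi|\le\mathrm{const}\cdot k^{-1/2}|\phi|$ in the metric $g_k$.

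Enlarge $W$ by an open collar to $\wh W$, and apply \ref{mohsen} three times, starting from the zero section and using successively smaller perturbations. We obtain $\eta>0$ and an asymptotically holomorphic $\sigma$ which satisfies \eqref{eq:tr} for each of the pairs
\[
(Q,H)=(W,TW),\qquad(\{c\}\times Y,\ \xi),\qquad(\{c\}\times\Gamma,\ \xi').
\]
(To use only closed $Q$, perform the first step on a double of $W$ in $\wh W\times\C$ which contains $W\times\{0\}$, and restrict.) Multiply $\sigma$ by a fixed cut-off function which is $0$ near $r=1$ and is $1$ outside $\{r<1+\delta\}$. It remains asymptotically holomorphic. Let $\chi(r)$ be a cut-off function equal to $1$ for $r\le1+3\delta$ and to $0$ near $1+4\delta$. Set
\[
u=\chi\,\phi\,e^{-2\pi k(r-c)},\qquad s=\sigma+u.
\]
Clearly (i) holds. Where $\chi\ne1$, the section $u$ and its derivatives are exponentially small. For $r\le 1+3\delta$ we have
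\begin{equation}\label{eq:du}
\nabla u=e^{-2\pi k(r-c)}d\phi-2\pi k\,u\,(dr+i\lambda).
\end{equation}
Hence $|\db s|\le\mathrm{const}\cdot k^{-1/2}(1+|u|)$. On $D$ we have $|u|=|\sigma|$, so $\db s=O(k^{-1/2})$ there. Therefore (ii) follows once we show that, for large $k$,
\begin{equation}\label{eq:claim}
\max(|s|,|\nabla s|)>\eta/2\quad\text{on }W.
\end{equation}

Suppose that \eqref{eq:claim} fails at points $x_k$ for a sequence $k\to\infty$. Then $\nabla u$ is bounded at these points. Put $t_k=\sqrt k\,(r(x_k)-c)$. If, along a subsequence, $x_k$ lies outside the collar or $t_k$ exceeds a positive constant, then $u$ and $\nabla u$ tend to $0$ at $x_k$. This contradicts \eqref{eq:tr} for $(W,TW)$. So $\limsup t_k\le0$, and \eqref{eq:du} applies. Evaluating it on $\partial_r$ and on $\xi$ gives, at $x_k$,
\[
|u|=e^{-2\pi\sqrt k\,t_k}|\phi|=O(k^{-1/2}),\qquad
e^{-2\pi\sqrt k\,t_k}\,\bigl|d\phi|_\xi\bigr|_{g_1}=O(k^{1/2}).
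\]
The function $|\phi|+|d\phi|_\xi|_{g_1}$ has a positive lower bound. Thus $e^{-2\pi\sqrt k\,t_k}=O(k^{1/2})$, and so $t_k\to0$. In other words, the $g_k$-distance from $x_k$ to $\{c\}\times Y$ tends to zero. Also $|\sigma(x_k)|\le\eta/2+o(1)$. After passing to a subsequence, there are two cases.

If $\sqrt k\,|\phi(x_k)|\to0$, then the $g_k$-distance from $x_k$ to $\{c\}\times\Gamma$ tends to zero. Since $\nabla\sigma$ and $\nabla^2\sigma$ are bounded, \eqref{eq:tr} gives $|\nabla\sigma|_{\xi'}|\ge\eta-o(1)$ at $x_k$. But $\nabla u$ vanishes on $\xi'$, so $|\nabla s|\ge\eta-o(1)$, a contradiction.

If $\sqrt k\,|\phi(x_k)|$ is bounded away from zero, then
\[
\bigl|\nabla u|_\xi\bigr|=|u|\,\frac{|d\phi|_\xi|_{g_1}}{\sqrt k\,|\phi|}\longrightarrow0,
\]
while \eqref{eq:tr} gives $|\nabla\sigma|_\xi|\ge\eta-o(1)$. This is again a contradiction, and (ii) is proved.

For (iii) we follow Donaldson's Morse-theoretic argument \cite{D}. Let $\phi=1$. Then $\db s$ and $\nabla\db s$ are $O(k^{-1/2})$ on all of $W$. On $W\setminus D$ put $h=\log|s|$, $A=\nabla s/s$ and $B=\db s/s$. We have $dh=\Re A$, $dA=-2\pi ik\omega$ and $A\circ J=iA-2iB$, whence
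\[
d(dh\circ J)=2\pi k\omega+2\Im dB.
\]
At a critical point of $h$ we have $|\partial s|=|\db s|=O(k^{-1/2})$. By \eqref{eq:claim}, $|s|>\eta/2$ there, and so $dB=(d^\nabla\db s)/s-A\wedge B=O(k^{-1/2})$. Consequently, for large $k$ and $v\ne0$,
\[
\operatorname{Hess}h(v,v)+\operatorname{Hess}h(Jv,Jv)=-d(dh\circ J)(v,Jv)<0.
\]
This persists after a small perturbation of $h$, near its compact critical set, to a Morse function. Every real subspace of dimension $>m$ contains a complex line, so all critical points have index $\ge m$. Finally, $h\to-\infty$ along $D$, and $h=2\pi k(c-r)$ near $\partial W$, where $h$ takes its maximum. So $W$ is obtained from a tubular neighbourhood of $D$ by attaching handles of index $\ge m$.
\end{proof}

\section{An overtwisted manifold with a fillable branched cover}

We first recall the symplectic structure on a branched cover, cf.\ \cite{G2}. Let $\pi\colon\Lambda\to W$ be a Hermitian line bundle with a unitary connection. Its total space carries the $1$-form $\mu=\frac12\Im(\bar v\,\nabla v)$, where $v$ is the tautological section. On each fibre $d\mu$ is the area form.

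\begin{lemma}\label{cover}
Let $(W^{2n},\omega)$ be compact, let $s$ be a section of $\Lambda^2$ satisfying \ref{divisor}{\rm(ii)}, and put $\wt W=\{v\in\Lambda\mid v^2=s\}$. For small $\eps>0$ the form $\pi^*\omega+\eps\,d\mu$ is symplectic on $\wt W$, and
\begin{equation}\label{eq:tan}
T\wt W\oplus\pi^*\Lambda^2\cong\pi^*(TW\oplus\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
The top power of the form is $\pi^*\omega^n+n\eps\,\pi^*\omega^{n-1}\wedge d\mu+O(\eps^2)$. On $\wt W$ the first term is non-negative, and it is positive away from $v=0$. Along $v=0$ we have $T\wt W=TD\oplus\Lambda$, so the second term is positive nearby. This proves the first assertion. For small $\eps$ the form is also symplectic on a neighbourhood of $\wt W$ in $\Lambda$, and the derivative of $v^2-s$ identifies the normal bundle of $\wt W$ with $\pi^*\Lambda^2$.
\end{proof}

By a \emph{framing} of a contact manifold $K$ we mean a stable complex trivialization, along $K$, of the tangent bundle of its symplectization. For an admissible function $\phi$ on $K$ put
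\[
\wt K=\{(y,v)\in K\times\C\mid v^2=\phi(y)\}.
\]
Any extension of $\phi$ to the symplectization satisfies \ref{divisor}(ii) near $K$. So \eqref{eq:tan}, with $\Lambda$ trivial, turns a framing $t$ of $K$ into a stable trivialization $\wt t$ along $\wt K$. The extensions form a convex set, so the homotopy class of $\wt t$ does not depend on the choice.

\begin{proposition}\label{K}
For every $n\ge2$ there is a closed overtwisted contact manifold $(K^{2n-1},\alpha)$, with a framing $t$ and an admissible function $\phi$, such that the following holds for all small $\eps>0$. The form $\alpha+\eps\mu$ is a positive contact form on $\wt K$, and this contact manifold has a Liouville filling $V$ such that $\wt t$ extends to a stable complex trivialization of $TV$.
\end{proposition}

The manifold $K$ will be an open book whose monodromy is a commutator, and $\wt K$ will be a spinal open book in the sense of \cite{LVW}.

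\begin{proof}
\emph{The monodromy.} Let $(\wh F,\beta)$ be the completed $A_2$ Milnor fibre of dimension $2n-2$, that is, the plumbing of two copies of $T^*S^{n-1}$. The Dehn twists $\tau_1,\tau_2$ in the two spheres satisfy the braid relation up to compactly supported symplectic isotopy \cite{KS}. With $\gamma=\tau_1\tau_2$, the commutator
\[
\psi=\tau_1^{-1}\gamma\,\tau_1\gamma^{-1}
\]
is therefore isotopic to $\tau_1^{-1}\tau_2$. Let $F\subset\wh F$ be a Liouville domain whose interior contains all the supports, and let $U=\wh F\setminus F$ be the cylindrical end. The open book with page $F$ and monodromy $\psi$ is a negative stabilization. So it is overtwisted, by \cite[Theorem 1.1]{CMP} for $n\ge3$ and by \cite{HKM} for $n=2$.

Let $\mathcal F\to S^1\vee S^1$ be the flat $\wh F$-bundle with monodromies $\tau_1,\tau_2$. We claim that its vertical tangent bundle has a stable complex trivialization which, on $U\times(S^1\vee S^1)$, is pulled back from $U$.

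Indeed, the mapping torus of a Dehn twist of $T^*S^{n-1}$ is the part of the fibration $q=\sum z_j^2\colon\C^n\to\C$ over the unit circle. The ends of the fibres form a trivial bundle over the whole disc; see \cite[\S1]{Se}. The isomorphism $\ker dq\oplus\C\cong\C^n$ stably trivializes the vertical bundle of the mapping torus. On the ends this trivialization extends over the disc, so it can be deformed there to one which is independent of the point of the circle. The trivializations of the two copies of $T^*S^{n-1}$ can be matched on the contractible plumbing region. This proves the claim.

\smallskip
\emph{The manifold $K$.} Let $\ell\colon S^1\to S^1\vee S^1$ be the commutator loop with monodromy $\psi$. Pull $\mathcal F$ back to $\{w\in\C\mid|w|>1\}$ by $\ell(w/|w|)$, and let $\mathcal E$ be the union of this bundle with $U\times\C$. On the mapping torus $\ell^*\mathcal F$ choose a $1$-form which is a primitive of the symplectic form on each fibre and equals $\beta$ on $U\times S^1$. It defines a form $\wh\beta$ on $\mathcal E$, equal to $\beta$ on $U\times\C$.

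Let $h\colon\wh F\to[0,\infty)$ be a smooth function which vanishes on $F$ and is, on $U$, an unbounded function of the cylindrical coordinate with positive derivative. Let $\kappa(|w|)$ be a smooth function which vanishes for $|w|\le1$, has positive derivative for $|w|>1$, and satisfies $\kappa(2)=1$. Put
\[
K=\{h+\kappa=1\}\subset\mathcal E,\qquad \nu=\tfrac b2\Im(\bar w\,dw),\qquad\alpha=(\wh\beta+\nu)|_K,
\]
where $b$ is a large constant. On $U\times\C$ the Liouville field of $\beta+\nu$ is transverse to $K$. The rest of $K$ is the mapping torus of $\psi|_F$ over $|w|=2$, and there $\alpha$ is contact for large $b$. This is the usual contact structure of the open book $(F,\psi)$, with binding $w=0$. (Adding a small positive multiple of $|w|^2$ to $\kappa$ makes the form adapted to it.) The tangent bundle of $\mathcal E$ is the sum of the vertical bundle and $\C$, so the claim gives a framing $t$.

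Put $\phi=w^5-\frac12$. Near the zeros of $\phi$ we have $K=\{h=1\}\times\{|w|<1\}$ and $\alpha=\beta+\nu$. There the Reeb field is tangent to the first factor. The contact hyperplane is the symplectic direct sum of that of the first factor and a lift of $\C$. So $\phi$ is admissible.

\smallskip
\emph{The filling.} The curve $S=\{v^2=w^5-\frac12\}\subset\C^2$ has genus two, and its part over $|w|>1$ is an annulus which double covers $\{|w|>1\}$. The manifold $\wt K$ is the hypersurface $\{h+\kappa=1\}$ in $\wt{\mathcal E}=\mathcal E\times_\C S$, and
\[
\alpha+\eps\mu=\wh\beta+\nu_\eps,\qquad\text{where }\nu_\eps=(\nu+\eps\mu)|_S.
\]
Since $S$ is a complex curve, $d\nu_\eps$ is an area form. For small $\eps$, the form $\nu_\eps$ is close to $\nu$, and hence positive, on the circles $|w|=\rho$ with $1\le\rho\le2$. The two arguments used for $K$ now show that $\wh\beta+b'\nu_\eps$ is a positive contact form on $\wt K$ for every $b'\ge1$.

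The loop $\ell^2$ is a product of two commutators. Hence the map $\ell(w/|w|)$ extends from the annulus to a map $S\to S^1\vee S^1$. The pull-back of $\mathcal F$ is a flat bundle $\wh V\to S$ which contains $\wt{\mathcal E}$. Put $V=\{h+\kappa\le1\}\subset\wh V$. This is a compact manifold with boundary $\wt K$.

Using a partition of unity on $S$, extend $\wh\beta$ from a neighbourhood of $\wt K$ to a $1$-form on $\wh V$ which is a primitive of the symplectic form on each fibre. By Thurston's argument \cite{Th}, $d(\wh\beta+b'\nu_\eps)$ is symplectic on $V$ for large $b'$. So $V$ is a Liouville domain, and by Gray's theorem it fills $(\wt K,\alpha+\eps\mu)$.

Finally, $TV$ is the sum of the vertical bundle and $TS$. The trivialization $\wt t$ is the sum of the vertical trivialization pulled back from $\mathcal F$ and the trivialization $TS\oplus\C\cong\C^2$ given by the equation of $S$. Both are defined on all of $V$.
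\end{proof}

\section{Realization of homotopy types by closed symplectic manifolds}

\begin{theorem}\label{main}
Let $n\ge2$, let $X$ be a connected CW-complex with finite $n$-skeleton, and let $a\in H^2(X)$ and $z\in H_{2n}(X)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\langle a^n,z\rangle>0$;
\item[(ii)] there are a closed connected symplectic manifold $(M^{2n},\omega)$ and an $n$-connected map $f\colon M\to X$ such that $[\omega]=f^*a$ and $f_*[M]$ is a positive multiple of $z$.
\end{enumerate}
\end{theorem}

Clearly (ii) implies (i). For the converse we may replace $X$ by a finite subcomplex which contains the $n$-skeleton and carries $z$. We may also rescale $a$. So we assume that $X$ is finite and that $a=c_1(L)$ for a Hermitian line bundle $L$. Let $T\to X$ be the unit circle bundle of $L$. Bundles over $X$ are pulled back to $T$ without change of notation.

\begin{definition}
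A \emph{symplectic cycle} is a closed symplectic manifold $(M,\omega)$ with a map $f\colon M\to X$ such that $[\omega]=f^*a$ and the complex bundle $TM$ is stably a pull-back from $X$. It \emph{represents} $z$ if $f_*[M]$ is a positive multiple of $z$.

A \emph{cap over $X$} is a cap $W$ with a map $g\colon W\to X$, a stable complex isomorphism $TW\cong g^*E$ for some bundle $E$ over $X$, and a lift of $g|_{\partial W}$ to $T$. We require that $g^*L$, trivialized by this lift, be a prequantization.
\end{definition}

A symplectic cycle $(M,\omega,f)$ determines a cap $N$ over $X$. Namely, let $\theta$ be a connection form on $f^*T$ with integral $1$ over the fibre and $d\theta=-\omega$. Let $\rho$ be the squared norm on $f^*L$, and put
\[
N=\{\rho\le\tfrac12\}\subset f^*L,\qquad\lambda=(\rho-1)\theta.
\]
The form $d\lambda=(1-\rho)\omega+d\rho\wedge\theta$ extends to a symplectic form on $N$, and the Liouville field $(\rho-1)\partial_\rho$ points inwards. The class $[d\lambda,\lambda]$ takes the value $1$ on the fibre discs, so it is the Thom class. This is also the relative Chern class defined by the tautological lift $\partial N\cong f^*T\to T$.

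Gluing a Liouville cobordism to a cap over $X$ gives a cap over $X$, provided that the map to $T$ and the stable complex isomorphism extend over the cobordism.

\begin{lemma}\label{cap}
Let $n\ge2$ and $z\in H_{2n}(X)$, and suppose that $a\cap z\neq0$ is represented by a symplectic cycle $M^{2n-2}$. Then there is a cap $W^{2n}$ over $X$ such that:
\begin{enumerate}
\item[(i)] $\partial W$ is a union of copies of the manifold $K$ from \ref{K}, with a constant multiple of $\alpha$ as contact form;
\item[(ii)] $\partial W$ is mapped to one point of $T$, and the resulting framing is $t$;
\item[(iii)] $g_*[W,\partial W]\in H_{2n}(X,\mathrm{pt})$ is a positive multiple of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale $z$ so that $f_*[M]=a\cap z$. Let $N$ be the cap determined by $M$, and let $E$ be its bundle over $X$.

If $n=2$, we first make a component of $\partial N$ overtwisted. Take a Legendrian unknot with $tb=-3$ and rotation number $0$ in a Darboux ball of $\partial N$. It is a stabilization, so contact $(+1)$-surgery on it gives an overtwisted manifold \cite{O}. Legendrian surgery on a push-off cancels this surgery, and so yields a Weinstein cobordism with positive end $\partial N$. Seen from $\partial N$, the cobordism consists of one $2$-handle attached along the unknot. Its first Chern class evaluates on the resulting sphere as the rotation number, up to sign, and so vanishes there; see \cite{DGS} for these facts. Make the map to $T$ constant on the ball and on the handle. Then the stable complex isomorphism extends, and we include this cobordism in $N$.

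Consider the Gysin sequence
\[
H_{2n}(T)\longrightarrow H_{2n}(X)\xrightarrow{\ a\cap\ }H_{2n-2}(X)\longrightarrow H_{2n-1}(T).
\]
The last map sends $f_*[M]$ to the class of $\partial N$, which is therefore zero. We are free to replace $N$ by several copies of itself, and $z$ by the same multiple. So by \ref{rec}(i) there is an $E$-manifold $C_0$ over $T$ such that $Z=N\cup C_0$ is a closed $E$-manifold over $X$. The pull-back of $L$ to $Z$ has a section which vanishes transversally, exactly along $M$. Hence the image $z'\in H_{2n}(X)$ of $[Z]$ satisfies $a\cap z'=a\cap z$, and $z-z'$ comes from $H_{2n}(T)$. Taking multiples again and adding a closed $E$-manifold over $T$ to $C_0$, we arrange that $z'=z$.

By \ref{rec}(i) for a point, a non-empty union of copies of $(K,t)$ is the negative boundary of a stably framed manifold. Map this manifold to a point of $T$ and add it to $C_0$. Since $T$ is connected, we can join all components by connected sums. We obtain a connected $E$-cobordism $C$ over $T$ from copies of $K$ to $\partial N$. Apply \ref{destab} and then \ref{flex}(ii) to make $C$ a Liouville cobordism, and put $W=N\cup C$. The connected sums do not affect the homology class. Attaching a piece of the symplectization at the negative end makes the contact form a small constant multiple of $\alpha$.
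\end{proof}

\begin{proposition}\label{steenrod}
For $n\ge1$, every $z\in H_{2n}(X)$ with $\langle a^n,z\rangle>0$ is represented by a symplectic cycle.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=1$, represent a positive multiple of $z$ by a connected surface $f\colon M\to X$. The degree of $f^*L$ is positive. Add trivial handles until this degree divides the Euler characteristic. Then $TM$ is a power of $f^*L$, and $f^*a$ contains an area form.

Let $n\ge2$. By induction, $a\cap z$ is represented by a symplectic cycle. Take the cap $W$ from \ref{cap}, and apply \ref{divisor} with $k$ even and with the function $\phi$ from \ref{K} on each boundary component. Multiply $s$ by a positive function so that $s=\phi$ near $\partial W$. Give $\Lambda=g^*L^{k/2}$ a connection which is trivial near $\partial W$, and form the branched cover $\pi\colon\wt W\to W$ of \ref{cover}.

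The primitive $\pi^*\lambda+\eps\mu$ makes $\wt W$ a cap whose boundary consists of copies of the contact manifold $\wt K$. Since $\mu$ is globally defined, the relative class of this cap is $\pi^*[\omega,\lambda]$. This is the pull-back of $a\in H^2(X,\mathrm{pt})$.

Glue a copy of $V$ to each copy of $\wt K$. We obtain a closed symplectic manifold $M$. Extend $g\pi$ to $f\colon M\to X$ by the constant map on the fillings. Then the symplectic class of $M$ is $f^*a$, and $f_*[M]=2g_*[W,\partial W]$. By \eqref{eq:tan}, $T\wt W$ is stably the pull-back of $E+L^{k/2}-L^k$. On the boundary this isomorphism is the trivialization $\wt t$, which extends over $V$. So $M$ is a symplectic cycle.
\end{proof}

\begin{proposition}\label{surgery}
Let $n\ge2$ and $1\le j\le n$. If $z\in H_{2n}(X)$ is represented by a symplectic cycle whose map to $X$ is $(j-1)$-connected, then it is represented by one whose map is $j$-connected.
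\end{proposition}

\begin{proof}
Let $f\colon M\to X$ be the given cycle, and let $N^{2n+2}$ be its cap. By \ref{rec}(ii), attaching finitely many $j$-cells to $M$ makes $f$ $j$-connected. Lift the map $D^j\to X$ of each cell to $T$. On the boundary of the cell, this lifts the attaching map to $f^*T=\partial N$. By \ref{rec}(ii) we can attach handles to $\partial N\times[0,1]$ along these lifts and obtain an $E$-cobordism $C$ over $T$. The manifold $W=N\cup C$ is homotopy equivalent to $M$ with the cells attached, so $g\colon W\to X$ is $j$-connected. In particular $W$, and hence $C$, is connected.

Up to homotopy, $C$ is obtained from $\partial N$ by attaching cells of dimension $\le n$. In this range the stable complex structure reduces to an almost complex structure on $C$ extending that of $N$. By \ref{flex}(i) we may assume that it is compatible with an overtwisted contact structure on the negative end $\partial W$. Since $\dim C\ge6$, Theorem \ref{flex}(ii) makes $C$ a Liouville cobordism. Thus $W$ is a cap over $X$.

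Apply \ref{divisor} with $\phi=1$. We obtain a closed symplectic submanifold $D^{2n}\subset W$ whose inclusion is $n$-connected. Hence $g|_D$ is $j$-connected. The symplectic class of $D$ is $g^*a$, and $TD$ is stably $g^*(E-L^k)$. Finally, $M$ and $D$ are dual to the relative Chern classes of $g^*L$ and $g^*L^k$. So $[D]=k[M]$ in $H_{2n}(W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a symplectic cycle from \ref{steenrod}. Its map to $X$ is $0$-connected. Apply \ref{surgery} for $j=1,\dots,n$.
\end{proof}

\begin{remark}
In general $f$ cannot be $(n+1)$-connected. Take $X=\CP^n\vee S^n$ and $z=[\CP^n]$. If $f^*$ were bijective on $H^n$, the class of $S^n$ would pair trivially with all of $H^n(M)$, contrary to Poincar\'e duality.
\end{remark}

The theorem applies to $X=Y\times\CP^n$ for every finite connected complex $Y$. It also applies to every closed connected oriented manifold $X^{2n}$ with $\langle a^n,[X]\rangle>0$, and then $f$ has positive degree. Here are two further consequences.

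\begin{corollary}\label{algebra}
Let $H$ be a graded commutative Poincar\'e duality algebra over $\Q$ of formal dimension $2n\ge4$, with $H^0=\Q$ and $H^1=0$. Let $a\in H^2$ satisfy $a^n\ne0$. Then there are a closed simply-connected symplectic manifold $(M^{2n},\omega)$ and an injective algebra homomorphism $H\to H^*(M)$ which sends $a$ to $[\omega]$ and is bijective in all degrees other than $n$.
\end{corollary}

\begin{proof}
By \cite{S}, $H=H^*(X)$ for a finite simply-connected complex $X$. Apply \ref{main}. The map $f^*$ is non-zero in degree $2n$, so it is injective by duality in $H$. It is bijective in degrees $<n$, and hence in degrees $>n$ by duality on both sides.
\end{proof}

\begin{corollary}\label{groups}
Let $n\ge2$. A finitely presented group $G$ is the fundamental group of a closed symplectically aspherical $2n$-manifold if and only if $a^n\ne0$ for some $a\in H^2(G;\Q)$.
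\end{corollary}

\begin{proof}
Let $M$ be such a manifold, with classifying map $f\colon M\to K(G,1)$. By Hopf's theorem, $[\omega]=f^*a$ for a real class $a$. The inequality $\langle a^n,f_*[M]\rangle>0$ persists for nearby rational classes.

Conversely, choose $z$ with $\langle a^n,z\rangle>0$, and take a $K(G,1)$ with finite $2$-skeleton. Apply \ref{main} to a finite subcomplex which contains the $2$-skeleton and carries $z$. Then $\pi_1(M)\cong G$, and $[\omega]$ is pulled back from $K(G,1)$.
\end{proof}

\section{Massey products, the Hard Lefschetz property and Betti numbers}

\begin{theorem}\label{tables}
The even dimensions in which each combination of properties is realized by a closed connected symplectic manifold are exactly those in the following table. In lines 1, 3 and 4 the manifolds can be chosen formal. In lines 5, 7 and 8 they can be chosen with a non-trivial triple Massey product.
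\end{theorem}

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
Line & Trivial Massey & Hard & Even & Symplectically & Simply\\
 & products & Lefschetz & $b_{2i+1}$ & aspherical & connected\\
\hline
1 & yes & yes & yes & $\ge2$ & $\ge2$\\
2 & yes & yes & no & none & none\\
3 & yes & no & yes & $\ge4$ & $\ge6$\\
4 & yes & no & no & $\ge4$ & $\ge8$\\
5 & no & yes & yes & $\ge4$ & $\ge8$\\
6 & no & yes & no & none & none\\
7 & no & no & yes & $\ge4$ & $\ge8$\\
8 & no & no & no & $\ge4$ & $\ge8$\\
\hline
\end{tabular}
\end{center}

\begin{proof}
By Poincar\'e duality, $(M^{2n},\omega)$ has the Hard Lefschetz property if and only if the forms $\int_M\omega^{n-i}uv$ on $H^i(M)$ are non-degenerate for $i<n$. For a manifold given by \ref{main}, these are positive multiples of the forms
\[
B_i(u,v)=\langle a^{n-i}uv,z\rangle\quad\text{on }H^i(X).
\]

\smallskip\noindent{\bf Lines 1, 2 and 6, and the lower bounds.}
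Tori and projective spaces realize line 1. For odd $i$ the forms above are skew-symmetric, which excludes lines 2 and 6, as in \cite{IRTU}. Surfaces and simply-connected symplectic $4$-manifolds belong to line 1. A simply-connected $6$-manifold is formal by \ref{formal}(i) and has even $b_3$, so it belongs to line 1 or 3.

For the other lines it suffices to treat the lowest dimension. Indeed, multiplying the examples below by $\mathbb T^2$ in the aspherical case, or by $S^2$ in the simply-connected case, does not change their line. It also preserves formality and non-trivial triple products.

\smallskip\noindent{\bf Line 5, symplectically aspherical case.}
Let $Y$ be the $3$-dimensional Heisenberg nilmanifold. Then $H^1(Y)$ has a basis $e_1,e_2$ with $e_1e_2=0$, and $\langle e_1,e_1,e_2\rangle$ is non-trivial. Put $X_1=Y\times\mathbb T^4$, and let $x_1,x_2,y_1,y_2$ be a basis of $H^1(\mathbb T^4)$. Put $a=e_1x_1+y_1y_2$. Let $z\in H_4(X_1)$ take the value $1$ on
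\[
e_1x_1y_1y_2,\qquad e_2x_2y_1y_2,
\]
and $0$ on the other elements of the K\"unneth basis. Then $\langle a^2,z\rangle=2$, and $(e_1,x_1)$, $(e_2,x_2)$, $(y_1,y_2)$ is a symplectic basis for $B_1$. So the $4$-manifold $M$ given by \ref{main} has the Hard Lefschetz property. It is symplectically aspherical because $X_1$ is aspherical. The Massey product is non-trivial in $X_1$, which retracts onto $Y$. It stays non-trivial in $M$, since $f^*$ is bijective on $H^1$ and injective on $H^2$.

\smallskip\noindent{\bf Line 5, simply-connected case.}
Let $Y=(S^2\vee S^2)\cup e^5$, where the cell is attached by the Whitehead product $[\iota_1,[\iota_1,\iota_2]]$. For the dual basis $x_1,x_2$ of $H^2(Y)$, the product $\langle x_1,x_1,x_2\rangle$ is a generator $p$ of $H^5(Y)$. Now put
\[
X_1=Y\times S^3\times S^3\times(\CP^4)^3.
\]
Denote the generators of the spheres by $v_1,v_2$, and those of the projective spaces by $a,y_1,y_2$. Let $z\in H_8(X_1)$ take the value $1$ on
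\[
a^4,\qquad a^2x_1y_1,\qquad a^2x_2y_2,\qquad av_1v_2,\qquad pv_1,
\]
and $0$ on the other elements of the K\"unneth basis. The forms $B_0$, $B_2$ and $B_3$ are non-degenerate, and $H^1(X_1)=0$. So \ref{main} gives a simply-connected Hard Lefschetz $8$-manifold $M$. Since $H^3(M)\cong H^3(X_1)$, every element of $\langle x_1,x_1,x_2\rangle$ in $M$ has the form $f^*(p+x_1u+u'x_2)$ with $u,u'\in H^3(X_1)$. Its product with $f^*v_1$ is non-zero on $[M]$. Hence the Massey product is non-trivial.

\smallskip\noindent{\bf Lines 7 and 8.}
Let $n=2$ in the aspherical case and $n=4$ in the simply-connected case. Apply \ref{main} to $X_1\times(S^{n-1})^j$ for $j=1,2$, pulling $a$ back from $X_1$ and pushing $z$ forward from $X_1\times\mathrm{pt}$. The Massey product survives by the same arguments. The new classes of degree $n-1$ lie in the radical of $B_{n-1}$, so the Hard Lefschetz property fails. The only non-zero Betti numbers of odd degree are $b_{n-1}(M)=b_{n+1}(M)$, and they have the parity of $j$. Thus $j=2$ gives line 7 and $j=1$ gives line 8.

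\smallskip\noindent{\bf Lines 3 and 4.}
Repeat the last construction with $\mathbb T^4$, respectively $\CP^4$, in place of $X_1$, using its symplectic class and its fundamental class. The map $f^*$ is bijective in degrees $\le n-1$ and injective in degree $n$. So the minimal models of $M$ and of the target agree in degrees $\le n-1$, and there all generators are closed. By \ref{formal}(ii), $M$ is formal. Thus $j=2$ gives line 3 and $j=1$ gives line 4.

It remains to realize line 3 by a simply-connected $6$-manifold. This is due to Gompf \cite{G1}. It also follows from \ref{main} with $X=\CP^3\times S^2$, $a$ the generator of $H^2(\CP^3)$, and $z=[\CP^3]$.
\end{proof}

\begin{thebibliography}{IKRT}

\bibitem[AGM]{AGM} D. Auroux, D. Gayet and J.-P. Mohsen, \emph{Symplectic hypersurfaces in the complement of an isotropic submanifold}, Math. Ann. 321 (2001).

\bibitem[BFM]{BFM} G. Bazzoni, M. Fern\'andez and V. Mu\~noz, \emph{Formality and the Lefschetz property in symplectic and cosymplectic geometry}, arXiv:1504.02451.

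\bibitem[Bo]{Bo} C. Bock, \emph{On low-dimensional solvmanifolds}, arXiv:0903.2926.

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem[CMP]{CMP} R. Casals, E. Murphy and F. Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019); arXiv:1503.06221.

\bibitem[C]{C} G. R. Cavalcanti, \emph{The Lefschetz property, formality and blowing up in symplectic geometry}, Trans. Amer. Math. Soc. 359 (2007); arXiv:math/0403067.

\bibitem[CFM]{CFM} G. R. Cavalcanti, M. Fern\'andez and V. Mu\~noz, \emph{Symplectic resolutions, Lefschetz property and formality}, Adv. Math. 218 (2008); arXiv:0710.0731.

\bibitem[DGS]{DGS} F. Ding, H. Geiges and A. Stipsicz, \emph{Surgery diagrams for contact 3-manifolds}, Turkish J. Math. 28 (2004).

\bibitem[D]{D} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

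\bibitem[EM]{EM} Y. Eliashberg and E. Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023); arXiv:1504.06312.

\bibitem[FM]{FM} M. Fern\'andez and V. Mu\~noz, \emph{Formality of Donaldson submanifolds}, Math. Z. 250 (2005).

\bibitem[FP]{FP} J. Fine and D. Panov, \emph{Symplectic domination}, Bull. London Math. Soc. 53 (2021).

\bibitem[Gi]{Gi} E. Giroux, \emph{Remarks on Donaldson's symplectic submanifolds}, arXiv:1803.05929.

\bibitem[G1]{G1} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).

\bibitem[G2]{G2} R. Gompf, \emph{Symplectically aspherical manifolds with nontrivial $\pi_2$}, Math. Res. Lett. 5 (1998).

\bibitem[HKM]{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem[IKRT]{IKRT} R. Ib\'a\~nez, J. K\c edra, Yu. Rudyak and A. Tralle, \emph{On fundamental groups of symplectically aspherical manifolds}, Math. Z. 248 (2004).

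\bibitem[IRTU]{IRTU} R. Ib\'a\~nez, Yu. Rudyak, A. Tralle and L. Ugarte, \emph{On certain geometric and homotopy properties of closed symplectic manifolds}, arXiv:math/0002071.

\bibitem[IMP]{IMP} A. Ibort, D. Mart\'{\i}nez-Torres and F. Presas, \emph{On the construction of contact submanifolds with prescribed topology}, J. Differential Geom. 56 (2000).

\bibitem[KRT]{KRT} J. K\c edra, Yu. Rudyak and A. Tralle, \emph{Symplectically aspherical manifolds}, arXiv:0709.1799.

\bibitem[KS]{KS} M. Khovanov and P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002).

\bibitem[LVW]{LVW} S. Lisi, J. Van Horn-Morris and C. Wendl, \emph{On symplectic fillings of spinal open book decompositions II: Holomorphic curves and classification}, arXiv:2010.16330.

\bibitem[Mi]{Mi} T. J. Miller, \emph{On the formality of $(k-1)$-connected compact manifolds of dimension less than or equal to $4k-2$}, Illinois J. Math. 23 (1979).

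\bibitem[Mo]{Mo} J.-P. Mohsen, \emph{Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces}, Ann. Fac. Sci. Toulouse Math. 28 (2019); arXiv:1307.0837.

\bibitem[N]{N} \emph{Some examples of aspherical symplectic four-manifolds}, arXiv:math/0002199.

\bibitem[O]{O} B. Ozbagci, \emph{A note on contact surgery diagrams}, Internat. J. Math. 16 (2005).

\bibitem[P]{P} F. Presas, \emph{Submanifolds of symplectic manifolds with contact border}, arXiv:math/0007037.

\bibitem[Se]{Se} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).

\bibitem[S]{S} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

\bibitem[Th]{Th} W. P. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976).

\bibitem[W]{W} C. T. C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

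\end{thebibliography}
\end{document}
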